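\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\fs}{\mathfrak s}

\title[Recovering an obstacle from its resonances]
{Recovering a planar obstacle from its scattering resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a generic smooth simply connected obstacle in the plane is determined up to congruence, among all smooth obstacles, by the resonances of the exterior Dirichlet Laplacian. The same holds for every ellipse, and for almost every obstacle whose exterior conformal map is a Laurent polynomial of a given degree $N\geq4$. No symmetry or convexity is assumed. Only resonances of arbitrarily small modulus are needed, and their multiplicities are not used. These resonances lie on distant sheets of the logarithmic cover, and we read from them the Laurent coefficients of the conformal map.
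\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the exterior version of Kac's question: do the resonances of an obstacle determine its shape? We show that in the plane the answer is yes for generic obstacles and for all ellipses. The argument depends on the dimension being even. Christiansen and Hislop \cite{ch} showed that the resonances on the $m$th sheet of the logarithmic cover are the zeros of a scalar function on the physical sheet, built from the scattering matrix and the integer $m$. We treat $m$ as a second spectral parameter and let it tend to infinity.

By an \emph{obstacle} we mean a nonempty bounded open set $\cO\subset\R^2=\C$ with smooth boundary $\Gamma$, such that $\C\setminus\overline\cO$ is connected. Let $P$ be the Dirichlet Laplacian on $\C\setminus\overline\cO$. The cut-off resolvent of $P$ at $\lambda^2$ continues meromorphically from the upper half plane to the logarithmic cover $\Lambda$ of $\C\setminus\{0\}$, and its poles are the \emph{resonances}. We write
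$$\Lambda_m=\{\lambda\in\Lambda:\ m\pi<\arg\lambda<(m+1)\pi\}.$$
Two obstacles have \emph{the same small resonances} if, for some $\epsilon>0$, their resonances in $\{\lambda\in\Lambda:|\lambda|<\epsilon\}$ form the same set. We say that $\cO$ is \emph{determined by its resonances} if every obstacle with the same small resonances is congruent to $\cO$.

After a translation, the exterior of a connected obstacle is the image of $\{|w|>1\}$ under a unique conformal map $c\Psi$, where $c>0$ is the logarithmic capacity and
\begin{equation}\label{eq:psi}
\Psi(w)=w+\sum_{k\geq1}a_kw^{-k}.
\end{equation}
The map $\Psi$ extends to a smooth embedding of $\{|w|\geq1\}$. The sequences $a=(a_k)$ which occur form an open subset $\cX$ of the Fr\'echet space $\fs$ of rapidly decreasing sequences. Thus $(0,\infty)\times\cX$ is the space of connected obstacles modulo translations, with its $C^\infty$ topology. Our main result is the following.

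\begin{thm}\label{thm:main}
\begin{enumerate}
\item[(a)] There is a dense $G_\delta$ set $\mathcal G\subset\cX$ such that every obstacle with $(c,a)\in(0,\infty)\times\mathcal G$ is determined by its resonances.
\item[(b)] Let $N\geq4$. A connected obstacle with $a_k=0$ for all $k>N$ is determined by its resonances, provided $(a_1,\dots,a_N)$ lies outside a certain proper real algebraic subset of $\C^N$.
\item[(c)] Every connected obstacle with at most one nonzero $a_k$ is determined by its resonances. In particular, so is every ellipse.
\end{enumerate}
\end{thm}

This theorem is proved in Section \ref{s:proofs}. The competing obstacle is not assumed to be generic, connected, or close to $\cO$.

The inverse problem for resonances is discussed in \cite{dh,zw}. Hassell and Zworski \cite{hzw} proved that a ball in $\R^3$ is determined by its Dirichlet resonances, and Christiansen \cite{cballs} treated balls with Neumann conditions in odd dimensions. In the plane, Zelditch \cite{zel} obtained uniqueness within a class of analytic obstacles made of two mirror-image components. To our knowledge, no connected obstacle other than a ball was known to be determined among all smooth ones. For comparison, the interior Dirichlet spectrum does not determine a polygon \cite{gww}, and the theorem of Hezari and Zelditch \cite{hezel} on hearing an ellipse requires small eccentricity.

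Along the way we find invariants of every connected obstacle.

\begin{thm}\label{thm:inv}
Let $\cO$ be a connected obstacle, and let $\tilde\cO$ be an obstacle with the same small resonances. Then $\tilde\cO$ is connected, $\tilde c=c$, and
\begin{equation}\label{eq:moments}
\sum_{k\geq1}k^{2j+1}|\tilde a_k|^2=\sum_{k\geq1}k^{2j+1}|a_k|^2,\qquad j=0,1,2,\dots.
\end{equation}
If $\partial\cO$ is real analytic, then so is $\partial\tilde\cO$, and $|\tilde a_k|=|a_k|$ for every $k$.
\end{thm}

We begin in Section \ref{s:small} with the result of \cite{ch}. If $S$ is the scattering matrix, $\lambda\in\Lambda_0$ and $m\geq1$, then $e^{im\pi}\lambda$ is a resonance exactly when $-1/m$ is an eigenvalue of $S(\lambda)-I$. Near $\lambda=0$ these eigenvalues come in pairs of size $\lambda^{2l}$. Each of them takes the value $-1/m$ along a sequence tending to zero, and analyticity then shows that the resonances determine it.

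Section \ref{s:leading} computes the leading terms of these eigenvalues. In Section \ref{s:large} we study the next three terms as $l\to\infty$. When $\Psi$ is a Laurent polynomial they agree with rational functions of $l$ up to rapidly decreasing errors. The residues of these functions give the moduli of Laurent coefficients of $\Psi$, $\Psi^2$ and $\Psi^3$, which is enough to recover the phases.

Several ingredients come from elsewhere. The single layer formula for $S$ is used by Eckmann and Pillet \cite{ep}. Faber polynomials were applied to layer potentials by Jung and Lim \cite{jl}, and our basis of solutions comes from Vekua's representation \cite{vekua}. Connectedness rests on the solution of Suita's conjecture \cite{blocki,gz}. The role of capacity at low energy is studied in \cite{cd}. The bounds implied by \eqref{eq:moments} are related to the compactness theorem of Hassell and Zelditch \cite{hzel} for isophasal obstacles. Resonances on the individual sheets have mostly been studied through their counting functions; see \cite{cobs,cun} and the references there.

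We do not prove that \emph{every} obstacle is determined by its resonances. The proof also needs infinitely many sheets, so it gives no information in odd dimensions.

\section{The single layer operator and resonances of small modulus}\label{s:small}

In this section $\cO$ need not be connected. We attach to it a determinant in two variables, and find out how much of this determinant the small resonances see.

Fix a smooth positive measure on $\Gamma$ and a number $R>\operatorname{diam}\cO$. When two obstacles are compared we use the same $R$ for both. Put $\kappa=\lambda^2/4$. Let $T(\kappa)$ and $V(\kappa)=\sum\kappa^nV_n$ be the operators on $\Gamma$ with kernels
$$J_0(\lambda r)=\sum_{n\geq0}\frac{(-\kappa r^2)^n}{n!^2}
\qquad\text{and}\qquad
2\sum_{n\geq0}\frac{(-\kappa r^2)^n}{n!^2}\Big(\log\frac Rr+\sum_{i=1}^n\frac1i\Big),$$
where $r=|x-y|$. By the series for the Hankel function, the single layer operator with kernel $\pi iH_0^{(1)}(\lambda r)$ equals $V(\kappa)+\tau(\lambda)T(\kappa)$, where
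$$\tau(\lambda)=\pi i-2\gamma-2\log(R\lambda/2),\qquad \tau(e^{im\pi}\lambda)=\tau(\lambda)-2\pi im,$$
and $\gamma$ is Euler's constant.

The operator $V_0:H^{-1/2}(\Gamma)\to H^{1/2}(\Gamma)$ is coercive \cite[Chapter 8]{mclean}. Hence $V(\kappa)$ is invertible for small $\kappa$, and coercive for small real $\kappa$. Since $T$ is smoothing, we may set
$$G(\kappa,\tau)=\det\big(I+\tau V(\kappa)^{-1}T(\kappa)\big)=\sum_{q\geq0}\Delta_q(\kappa)\tau^q.$$
This function is holomorphic for small $\kappa$ and all $\tau\in\C$. It does not depend on the measure chosen on $\Gamma$.

For $l\geq0$ define
\begin{equation}\label{eq:jl}
j_l=\sum_{n\geq0}\frac{(-\kappa)^n}{n!}\,\bar z^n\,\frac{l!\,z^{l+n}}{(l+n)!},
\end{equation}
and obtain $j_{-l}$ by exchanging $z$ and $\bar z$. Graf's addition theorem reads
$$J_0(\lambda|x-y|)=\sum_{l\in\Z}\omega_l\,j_l(x)j_{-l}(y),\qquad \omega_l=\frac{\kappa^{|l|}}{|l|!^2}.$$
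For real $\kappa$ put $B(u,v)=\int_\Gamma\bar v\,V(\kappa)^{-1}u$ and $K_{l'l}=B(j_l,j_{l'})$. Expanding the determinant in principal minors gives
\begin{equation}\label{eq:minors}
\Delta_q=\sum_{I\subset\Z,\ |I|=q}\omega_I\det K_I,\qquad \omega_I=\prod_{l\in I}\omega_l.
\end{equation}
The sum converges because $|K_{l'l}|\leq C^{1+|l|+|l'|}$. At $\kappa=0$ the $j_l$ are harmonic polynomials, which are linearly independent on $\Gamma$. So all the minors are positive there, and
\begin{equation}\label{eq:order}
\Delta_q=\delta_q\kappa^{\nu_q}(1+O(\kappa)),\qquad \delta_q>0,\quad \nu_q=\lfloor q^2/4\rfloor.
\end{equation}
In particular
$$Q_L(\kappa)=\frac{\Delta_{2L+1}(\kappa)}{\omega_L^2\,\Delta_{2L-1}(\kappa)}$$
is holomorphic and nonzero at $\kappa=0$.

\begin{prop}\label{p:data}
If $\cO$ and $\tilde\cO$ have the same small resonances, then $\delta_q/\delta_1=\tilde\delta_q/\tilde\delta_1$ for $q\geq1$, and $Q_L=\tilde Q_L+O(\kappa^4)$ for $L\geq4$.
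\end{prop}

We need two lemmas. The first restates the result of Christiansen and Hislop.

\begin{lemma}\label{l:ch}
For all sufficiently small $\lambda\in\Lambda_0$ and all $m\geq1$, the point $e^{im\pi}\lambda$ is a resonance if and only if $G(\kappa,\tau(\lambda)-2\pi im)=0$.
\end{lemma}

\begin{proof}
There are no resonances on $\Lambda_0$. So by \cite[Proposition 3.5 and Corollary 4.9]{ch}, $e^{im\pi}\lambda$ is a resonance if and only if $\det(I+m(S(\lambda)-I))=0$.

Let $u_l=J_{|l|}(\lambda|x|)e^{il\arg x}$. The operator $V+\tau T$ is invertible for $\lambda\in\Lambda_0$, and the wave scattered from $u_l$ is the single layer potential of $-(V+\tau T)^{-1}u_l$. Expand this potential by Graf's theorem and use $2J_l=H_l^{(1)}+H_l^{(2)}$. We find that $S-I$ is unitarily equivalent to the matrix with entries $-2\pi i\int_\Gamma u_{-l'}(V+\tau T)^{-1}u_l$. Since $\sum u_l\otimes u_{-l}=T$,
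$$\det(I+m(S-I))=\det\big(I-2\pi im(V+\tau T)^{-1}T\big)=\frac{G(\kappa,\tau-2\pi im)}{G(\kappa,\tau)}.\qedhere$$
\end{proof}

\begin{lemma}\label{l:branches}
For $l\geq1$ the function $G_l(\kappa,\zeta)=\kappa^{l^2}G(\kappa,\kappa^{-l}\zeta)$ extends holomorphically to $\kappa=0$. Counted with multiplicity, it has exactly two zeros $\zeta_l^\pm(\lambda)$ with finite nonzero limits as $\lambda\to0$. They are holomorphic near $\lambda=0$, and $\zeta_l^\pm(0)$ is real.

Let $\sigma_q$ be the $q$th elementary symmetric function of all the $\mu_l^\pm=-\kappa^l/\zeta_l^\pm$, $l\geq1$. Then there is a holomorphic function $\mu_0$, with $\mu_0(0)=\delta_1$, such that as formal power series
\begin{equation}\label{eq:symm}
\Delta_q=\mu_0\sigma_{q-1}+\sigma_q,\qquad q\geq1.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:order}, the coefficient of $\zeta^q$ in $G_l$ vanishes at $\kappa=0$ to order $\nu_q-lq+l^2=\lfloor(q-2l)^2/4\rfloor$. So $G_l$ extends, and
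$$G_l(0,\zeta)=\zeta^{2l-1}(\delta_{2l-1}+\delta_{2l}\zeta+\delta_{2l+1}\zeta^2).$$
The two zeros near the nonzero roots solve a monic quadratic equation with coefficients holomorphic in $\kappa$. Its discriminant is an even function of $\lambda$, so the zeros are holomorphic in $\lambda$. For small $\kappa>0$ the operator $V^{-1}T$ is self-adjoint for the inner product defined by $V$, and so the zeros are real.

The $\mu_l^\pm$ are eigenvalues of $V^{-1}T$. Since $G(0,\tau)=1+\delta_1\tau$, there is one more eigenvalue $\mu_0$, which tends to $\delta_1$. For each $J$, the operator $V^{-1}T$ differs from one of rank $2J+1$ by $O(\kappa^{J+1})$ in trace norm. For small $\kappa>0$, the eigenvalues other than $\mu_0,\mu_1^\pm,\dots,\mu_J^\pm$ therefore have absolute sum $O(\kappa^{J+1})$. As $\Delta_q$ is the $q$th elementary symmetric function of all the eigenvalues, \eqref{eq:symm} follows.
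\end{proof}

\noindent{\em Proof of Proposition \ref{p:data}.}
Fix $l\geq1$, and let $\zeta$ be one of the $\zeta_l^\pm$. Consider the equation
\begin{equation}\label{eq:sample}
\kappa^l\big(\tau(\lambda)-2\pi im\big)=\zeta(\lambda).
\end{equation}
Substitute $\lambda=2m^{-1/(2l)}\xi$. As $m\to\infty$, the equation converges locally uniformly in $\Im\xi>0$ to $-2\pi i\xi^{2l}=\zeta(0)$. This has a root with $\Im\xi>0$, because $\zeta(0)$ is real and nonzero. By Hurwitz's theorem, \eqref{eq:sample} has solutions $\lambda_m\in\Lambda_0$ with $\lambda_m\to0$.

By Lemma \ref{l:ch}, $e^{im\pi}\lambda_m$ is a resonance of $\cO$, and hence of $\tilde\cO$ when $m$ is large. Applying the lemma to $\tilde\cO$, we see that the holomorphic germ $\tilde G_l(\lambda^2/4,\zeta(\lambda))$ vanishes at $\lambda_m$ for all large $m$. So it vanishes identically, and $\zeta$ is one of the $\tilde\zeta_l^\pm$. By symmetry the two unordered pairs of germs coincide. Therefore $\sigma_q=\tilde\sigma_q$ for all $q$.

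Now $\sigma_q=O(\kappa^{\nu_{q+1}})$. So \eqref{eq:symm} shows that $\delta_q/\delta_1$ is the leading coefficient of $\sigma_{q-1}$, and that
$$\frac{\Delta_{2L+1}}{\Delta_{2L-1}}=\frac{\sigma_{2L}}{\sigma_{2L-2}}\big(1+O(\kappa^L)\big).$$
Both assertions follow. \qed

\section{Preliminary results on the leading coefficients}\label{s:leading}

Here we evaluate the numbers $\delta_q$ for a connected obstacle, and use them to recognize connectedness and capacity.

\subsection{Faber polynomials and Grunsky coefficients}

Let $\cO$ be connected with $c=1$. Parametrize $\Gamma$ by $z=\Psi(e^{i\theta})$, use the measure $d\theta/2\pi$, and write $e_l=e^{il\theta}$. The Grunsky coefficients are defined by
\begin{equation}\label{eq:grunsky}
\log\frac{\Psi(w)-\Psi(w')}{w-w'}=-\sum_{j,k\geq1}b_{jk}w^{-j}w'^{-k}.
\end{equation}
They are symmetric in $j,k$ and are polynomials in $a$. For example,
\begin{equation}\label{eq:blow}
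b_{1k}=a_k,\qquad b_{22}=a_3+\tfrac12a_1^2,\qquad b_{23}=a_4+a_1a_2.
\end{equation}
They decrease rapidly in $j+k$, since the left side of \eqref{eq:grunsky} is smooth up to $|w|=|w'|=1$.

The Faber polynomial $F_l(z)$ is the polynomial part of $(\Psi^{-1}(z))^l$ at infinity. It is monic of degree $l$, and on $\Gamma$ we have \cite[Chapter 3]{pom}
\begin{equation}\label{eq:faber}
F_l=e_l+l\sum_{k\geq1}b_{lk}e_{-k},\qquad l\geq1.
\end{equation}
Let $C_{p,q}$ be the matrix $(\sqrt{jk}\,b_{jk})_{j\leq p,\,k\leq q}$, and put $d_{p,q}=\det(I-C_{p,q}C_{p,q}^*)$.

\begin{lemma}\label{l:leading}
If $c=1$, then $\delta_5/\delta_1$ and $\delta_6/\delta_1$ are universal positive multiples of $d_{2,2}$ and $d_{2,3}$. For a connected obstacle of any capacity $c$,
$$\delta_2/\delta_1=2c^2,\qquad \lim_{L\to\infty}Q_L(0)^{1/(4L)}=c.$$
\end{lemma}

\begin{proof}
Let $c=1$. By \eqref{eq:grunsky} the kernel of $V_0$ is
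\begin{equation}\label{eq:V0}
2\log R+\sum_{l\neq0}\frac{e^{il(\theta-\theta')}}{|l|}+2\Re\sum_{j,k\geq1} b_{jk}e^{-ij\theta-ik\theta'}.
\end{equation}
Hence $V_01=2\log R$ and $V_0e_l=F_l/l$ for $l\geq1$. So at $\kappa=0$, for $l,l'\geq1$,
$$B(F_l,1)=0,\qquad B(F_l,F_{l'})=l\delta_{ll'},\qquad B(F_l,\overline{F_{l'}})=ll'b_{ll'}.$$
Passing from monomials to Faber polynomials is a triangular change of basis with diagonal entries $1$. Thus $\det K_{[-p,q]}(0)=\delta_1\,p!\,q!\,d_{p,q}$, where $[-p,q]$ denotes an interval of integers.

The leading term of \eqref{eq:minors} comes from $I=[-L,L]$ if $q=2L+1$, and from $[-L+1,L]$ and its reflection if $q=2L$. This gives the first assertion, as well as $\delta_2/\delta_1=2$ and $Q_L(0)=L^2d_{L,L}/d_{L-1,L-1}$. The coercivity of $V_0$ gives $\sup_L\|C_{L,L}\|<1$, so $d_{L,L}$ has a positive limit.

Finally, multiplying $\cO$ and $R$ by $c$ replaces $G(\kappa,\tau)$ by $G(c^2\kappa,\tau)$.
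\end{proof}

\subsection{Connectedness and capacity}

For any obstacle let $\Omega=\C\setminus\overline\cO$. Let $\beta$ be the squared norm of the functional $g\mapsto\lim_{z\to\infty}z^2g(z)$ on the holomorphic functions in $L^2(\Omega)$. This is the Bergman kernel of $\Omega\cup\{\infty\}$ at $\infty$, in the coordinate $1/z$.

We use Suita's conjecture, proved by B\l ocki \cite{blocki}, with its case of equality, due to Guan and Zhou \cite{gz}. It states that the capacity satisfies $c^2\leq\pi\beta$, with equality only if $\Omega\cup\{\infty\}$ is conformally a disc with a closed polar set removed. Since $\Gamma$ is smooth, equality forces $\cO$ to be connected.

\begin{lemma}\label{l:connected}
If $\cO$ is connected and $\tilde\cO$ has the same small resonances, then $\tilde\cO$ is connected and $\tilde c=c$.
\end{lemma}

\begin{proof}
We show that every obstacle satisfies
\begin{equation}\label{eq:twofacts}
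\delta_2/\delta_1=2\pi\beta,\qquad \limsup_{L\to\infty}Q_L(0)^{1/(4L)}\leq c.
\end{equation}
Applied to $\tilde\cO$, together with Proposition \ref{p:data} and Lemma \ref{l:leading}, this gives $\pi\tilde\beta=c^2\leq\tilde c^2$. Suita's inequality is then an equality for $\tilde\cO$, and the lemma follows.

Take $\kappa=0$. By \eqref{eq:minors}, $\delta_2/\delta_1=2\min_\alpha B(z+\alpha,z+\alpha)$. At the minimum the density $V_0^{-1}(z+\alpha)$ has integral zero. Its potential $u$ is therefore bounded and harmonic in $\Omega$, and equals $z+\alpha$ on $\overline\cO$. Green's formula and the identity $\int_\C|\partial u|^2=\int_\C|\bar\partial u|^2$ give
$$B(z+\alpha,z+\alpha)=\frac1{4\pi}\int_\C|\nabla u|^2=\frac1\pi\int_\Omega|\bar\partial u|^2.$$
Let $g\in L^2(\Omega)$ be holomorphic and smooth up to $\Gamma$; such functions are dense. By Stokes' theorem,
$$\int_\Omega g\,\bar\partial u=-\frac1{2i}\oint_\Gamma g(z)(z+\alpha)\,dz=-\pi\lim_{z\to\infty}z^2g(z).$$
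The conjugate of $\bar\partial u$ is holomorphic in $\Omega$, so $\pi^2\beta=\int_\Omega|\bar\partial u|^2$. This proves the first part of \eqref{eq:twofacts}.

Next, $Q_L(0)=\det K_{[-L,L]}(0)/\det K_{[-L+1,L-1]}(0)$ is a quotient of Gram determinants. Hence
$$Q_L(0)\leq B(p,p)^2\leq C\|p\|_{C^1(\Gamma)}^4$$
for every monic polynomial $p$ of degree $L$. Take for $p$ the Chebyshev polynomial of a closed neighborhood of $\overline\cO$, and use Cauchy's estimates. Then the upper limit in \eqref{eq:twofacts} is at most the capacity of that neighborhood. Shrinking the neighborhood finishes the proof.
\end{proof}

\section{Large angular momentum and the Laurent coefficients}\label{s:large}

Throughout this section $\cO$ is connected and $c=1$. We set $a_{-1}=1$ and $a_0=0$, and write $(\Psi^n)_m$ for the coefficient of $w^{-m}$ in $\Psi^n$. Define $A_n(L)$ by
$$\frac12\log\frac{Q_L(\kappa)}{Q_L(0)}=\kappa A_1(L)+\kappa^2A_2(L)+\kappa^3A_3(L)+O(\kappa^4).$$

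\begin{prop}\label{p:asym}
For $n=1,2,3$ there is a formal Laurent series $\cA_n(a;L)$ in $1/L$, whose coefficients are continuous functions of $a\in\fs$, with the following properties.
\begin{enumerate}
\item[(i)] If $a\in\cX$, then $\cA_n$ is the asymptotic expansion of $A_n(L)$ as $L\to\infty$.
\item[(ii)] We have
$$\cA_1=\sum_{j\geq0}\frac2{L^{2j+1}}\sum_{k\geq1}k^{2j+1}|a_k|^2-\frac{2L}{L^2-1}-\frac4{L(L^2-1)}.$$
\item[(iii)] Let $N\geq2$, and suppose $a_k=0$ for $k>N$. Then $\cA_n$ is the expansion at infinity of a rational function of $L$. For $n=2,3$ and integers $m$ with $(n-1)N<m\leq nN$, its residue at $L=m$ is
$$\frac m{n!^2}\,|(\Psi^n)_m|^2+\rho_{n,m,N}\,|a_N|^{2n-2},$$
where $\rho_{n,m,N}$ does not depend on $a$.
\end{enumerate}
\end{prop}

The proof occupies the rest of this section. We compute modulo $\kappa^4$, and treat $\kappa$ as real.

\subsection{A basis adapted to the boundary}

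We call a matrix $(M_{l'l})_{l,l'\in\Z}$ \emph{banded} if, for some $r$ and all $s$, its entries are $O(\langle l\rangle^r\langle l-l'\rangle^{-s})$. We call it \emph{negligible} if its entries decrease rapidly in $|l|+|l'|$. Banded matrices form an algebra in which the negligible ones form an ideal. We write $\equiv$ for equality modulo this ideal. Operators on $\Gamma$ are identified with their matrices in the basis $e_l$. Let
$$De_l=\max(|l|,1)e_l,\qquad Ze_l=\sum_{k\geq-1}a_ke_{l-k},\qquad Ye_l=-\sum_{k\geq-1}ka_ke_{l-k}.$$
Thus $Z$ and $Y$ are multiplication by $\Psi$ and by $w\Psi'$.

By \eqref{eq:V0}, $V_0\equiv D^{-1}$, and hence $V_0^{-1}\equiv D$. Multiplying a kernel by $|z-z'|^2$ amounts to taking commutators with $Z$ and $Z^*$. Therefore
\begin{equation}\label{eq:Vn}
V_n\equiv\frac{(-1)^n}{n!^2}\,\ad_Z^n\ad_{Z^*}^nD^{-1}.
\end{equation}

The functions $j_l$ are not banded, so we replace them. For $l\geq1$ the polynomial
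\begin{equation}\label{eq:prim}
\sum_{-1\leq k<l}\frac{-ka_k}{l-k}F_{l-k}
\end{equation}
is a primitive of $F_l$. To see this, integrate $w^l\Psi'(w)\,dw$ term by term and take polynomial parts in $z$. Let $F_{l,0}=F_l$, and let $F_{l,n}$ be the primitive of $F_{l,n-1}$ obtained from \eqref{eq:prim} by linearity. Put
$$f_l=\sum_{n=0}^3\frac{(-\kappa)^n}{n!}\bar z^nF_{l,n}(z),\qquad f_{-l}=\overline{f_l},\qquad f_0=j_0.$$
Let $E=\sum\kappa^nE_n$ be the matrix whose $l$th column consists of the Fourier coefficients of $f_l|_\Gamma$. By \eqref{eq:faber} and \eqref{eq:prim}, each $E_n$ is banded, $E_0\equiv I$, and
\begin{equation}\label{eq:En}
E_n\equiv\frac{(-1)^n}{n!}(Z^*)^n(D^{-1}Y)^n\qquad\text{on the columns }l>0.
\end{equation}

Let $\cP_M$ be the span of the $j_l$, $|l|\leq M$, over $\C[\kappa]/(\kappa^4)$. Define $c_i(l)$ by $(\Psi(w)/w)^l=\sum c_i(l)w^{-i}$. These are polynomials in $l$ and $a$, with $c_0=1$ and $c_1=0$.

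\begin{lemma}\label{l:basis}
For $M\geq3$ the $f_l$ with $|l|\leq M$ form a basis of $\cP_M$. For $l>3$,
\begin{equation}\label{eq:change}
j_l-\sum_{0\leq i<l}c_i(l)f_{l-i}\in\cP_3.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that in the definition of $f_l$ we used the primitives which vanish at $z=0$. By \eqref{eq:jl}, we would obtain the combination of $j_0,\dots,j_l$ whose coefficients are those of $F_l$.

The difference between the two choices has the form $\sum_{n=1}^3\kappa^n\bar z^np_n(z)$ with $\deg p_n<n$. It solves $(\partial\bar\partial+\kappa)u=0$ modulo $\kappa^4$, and it contains only the angular modes $-1,-2,-3$. A polynomial solution in the mode $l$ is a multiple of $j_l$, so the difference lies in $\kappa\cP_3$. Both statements now follow from $z^l=\sum_{i\leq l}c_i(l)F_{l-i}$.
\end{proof}

\subsection{An expansion in paths}

The Gram matrix of the $f_l$ for the form $B$ is
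$$W=E^*V^{-1}E=W_0+W',\qquad W'=\kappa W_1+\kappa^2W_2+\kappa^3W_3.$$
Each $W_n$ is banded, and $W_0\equiv D$. Moreover $W_0$ is bounded below by a positive multiple of $D$. Indeed, the proof of Lemma \ref{l:leading} gives $E_0=V_0D'$, with $D'$ diagonal and comparable to $D$, so that $W_0=D'V_0D'$.

Let $\Pi$ be the projection onto the indices $|l|\leq M$. By the lower bound and the resolvent identity, $(\Pi W_0\Pi)^{-1}\equiv\Pi D^{-1}$ uniformly in $M$. Consider the Schur complement
$$\Sigma^M=W-W\Pi(\Pi W\Pi)^{-1}\Pi W.$$
It is the Gram matrix of the $f_l$, $|l|>M$, after projecting off $\cP_M$. On the indices $|l|>M$ we have, uniformly in $M$,
\begin{equation}\label{eq:schur}
\Sigma^M\equiv D+W'-W'\Pi D^{-1}W'+W'\Pi D^{-1}W'\Pi D^{-1}W'.
\end{equation}

We need only the entries for which $M$, $|l|$ and $|l'|$ differ from $L$ by fixed integers. Those with $ll'<0$ are $O(L^{-\infty})$. Those with $l,l'<0$ are the conjugates of those with $l,l'>0$.

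For $l,l'>0$, insert \eqref{eq:Vn}, \eqref{eq:En} and the Neumann series of $V^{-1}$ into \eqref{eq:schur}. Since all factors are banded, intermediate indices outside $[L/2,2L]$ contribute $O(L^{-\infty})$. Up to such an error, the coefficient of $\kappa^n$ in $\Sigma^M_{l'l}$ is therefore the $(l',l)$ entry of a finite linear combination of \emph{words of order $n$}. These are products of factors $D^{\pm1}$ and $\Pi$ with exactly $n$ \emph{down letters} $Z,Y$ and $n$ \emph{up letters} $Z^*,Y^*$.

An entry of a word is a sum over paths from $l$ to $l'$. We say that the index $L-s$ has \emph{depth} $s$. The rules are as follows.
\begin{itemize}
\item A down letter increases the depth by some $k\geq-1$, with weight $a_k$ or $-ka_k$.
\item An up letter decreases the depth by some $k\geq-1$, with weight $\bar a_k$ or $-k\bar a_k$.
\item A factor $D^{\pm1}$ at depth $s$ has weight $(L-s)^{\pm1}$.
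\item A factor $\Pi$ restricts the depth, in a way which does not depend on $L$.
\end{itemize}
Expand the weights in powers of $1/L$. Each coefficient is then a sum of monomials of degree $2n$ in the $a_k,\bar a_k$, multiplied by numbers which grow at most polynomially in the indices $k$. It is therefore defined and continuous on all of $\fs$. Since $a$ decreases rapidly, the resulting series is an asymptotic expansion of the entry. If $a$ has finite support there are only finitely many paths, and their sum is rational in $L$.

We now express $Q_L$ through these entries. Let
$$X_M=\sum_{|I|=2M+1}\frac{\omega_I\det K_I}{\omega_{[-M,M]}\det K_{[-M,M]}}.$$
By \eqref{eq:minors} and Lemma \ref{l:basis},
\begin{equation}\label{eq:QL}
Q_L=\big(\Sigma^{L-1}_{LL}\big)^2\,\frac{X_L}{X_{L-1}}+O(L^{-\infty}),
\end{equation}
where the error refers to each of the first four coefficients in $\kappa$.

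Call $t=\sum_{l\in I}|l|-M(M+1)$ the \emph{excess} of $I$. Only sets with $t\leq3$ matter, and the term with $t=0$ equals $1$. A set of excess $t$ satisfies
$$[-M+t,M-t]\subset I\subset[-M-t,M+t].$$
So there are finitely many patterns, and they do not depend on $M$. The ratio $\omega_I/\omega_{[-M,M]}$ is $\kappa^t$ times a product of factors $l^{-2}$ with $M-t<l\leq M+t$. By Lemma \ref{l:basis},
\begin{equation}\label{eq:ratio}
\frac{\det K_I}{\det K_{[-M,M]}}
=\frac{\det\,(U^*\Sigma^{M-t}U)_{I\setminus[-M+t,M-t]}}{\det\,(U^*\Sigma^{M-t}U)_{[-M,M]\setminus[-M+t,M-t]}}.
\end{equation}
Here $U$ is the triangular matrix given by \eqref{eq:change} and its conjugate, on the indices $M-t<|l|\leq M+t$. Its entries are the $c_i(l)$ and $\overline{c_i(l)}$ with $i<2t$. In particular $U=I$ when $t=1$. At $\kappa=0$, the denominator in \eqref{eq:ratio} is $\prod_{M-t<l\leq M}l^2+O(M^{-\infty})$.

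Take the logarithm of \eqref{eq:QL}, expand in $\kappa$, and replace every entry of a Schur complement by its formal series. This defines $\cA_n(a;L)$ for all $a\in\fs$. It proves (i), the continuity of the coefficients, and the rationality claimed in (iii).

To prove (ii), note that the terms of $W_n$ containing a single factor of positive order are
\begin{equation}\label{eq:single}
DE_n+E_n^*D-DV_nD.
\end{equation}
For $n=1$ there are no others, and \eqref{eq:Vn} and \eqref{eq:En} give the formal series
$$(E_1)_{LL}=\sum_{k\geq-1}\frac{k|a_k|^2}{L-k},\qquad
(V_1)_{LL}=\sum_{k\geq-1}|a_k|^2\Big(\frac1{L-k}+\frac1{L+k}-\frac2L\Big).$$
So the coefficient of $\kappa$ in $\Sigma^{L-1}_{LL}/L$ is
$$2(E_1)_{LL}-L(V_1)_{LL}=\sum_{k\geq-1}k|a_k|^2\Big(\frac1{L-k}+\frac1{L+k}\Big).$$
There are four sets of excess one, obtained by replacing one of $\pm M$ by one of $\pm(M+1)$. Each contributes $\kappa/(M(M+1))$ to $X_M$ at first order. Substituting in \eqref{eq:QL} gives (ii).

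\subsection{The outermost poles}

It remains to compute the residues in (iii). Let $a_k=0$ for $k>N$, let $n\in\{2,3\}$, and let $m>(n-1)N$. A path can have a pole at $L=m$ only if it reaches depth $m$.

Consider a word of order $n'$, and a path whose endpoints have depth at most $t$. Suppose that $i$ down letters and $j$ up letters have acted. Measuring from each end of the path, we see that the current depth $s$ satisfies
\begin{equation}\label{eq:depth}
s\leq t+iN+j,\qquad s\leq t+(n'-j)N+(n'-i).
\end{equation}
Averaging the two bounds gives
\begin{equation}\label{eq:average}
s\leq t+n'N-\tfrac12(n'-i+j)(N-1)\leq t+n'N.
\end{equation}
If both bounds in \eqref{eq:depth} are equalities, then every step is extreme, with $k=N$ or $k=-1$. The monomial of the path is then $a_N^i\bar a_N^{\,n'-j}$.

First consider the terms coming from $\log X_L$ and $\log X_{L-1}$. A word belonging to a set of excess $t\geq1$ has order $n'\leq n-t$, and its endpoints have depth at most $t$. The explicit denominators belonging to this set have depth at most $t$ as well. So all poles satisfy $L\leq t+n'N$.

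Since $N\geq2$, this bound is at most $(n-1)N$ unless $t=1$ and $n'=n-1$. In that case depth $m$ is reached only if $m=(n-1)N+1$ and the monomial is $|a_N|^{2n-2}$. The remaining factors then have order zero, and do not depend on $a$ because $U=I$. These terms therefore contribute only to $\rho_{n,m,N}$.

Next consider $\log(\Sigma^{L-1}_{LL}/L)$, where $t=0$. Words of order less than $n$ do not reach depth $m$. For a word of order $n$, \eqref{eq:depth} and \eqref{eq:average} show that depth $m$ can be reached only in two ways:
\begin{itemize}
\item at $(i,j)=(n,0)$;
\item at $(i,j)=(n-1,1)$, with $m=(n-1)N+1$ and monomial $|a_N|^{2n-2}$.
\end{itemize}
The second way again contributes only to $\rho_{n,m,N}$.

In the first way, all down letters act before all up letters. Each of $E_p$, $E_p^*$ and $V_p$ with $p\geq1$ contains letters of both kinds. So the word must come from \eqref{eq:single}, and we are left with the residue of
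$$(E_n)_{LL}+(E_n^*)_{LL}-\frac L{n!^2}\big((Z^*)^nD^{-1}Z^n\big)_{LL}.$$
The last term has residue $-m|(\Psi^n)_m|^2/n!^2$.

For the first term, put $g_0=w^m$. For $1\leq p\leq n-1$, let $g_p$ be the primitive of $g_{p-1}\,d\Psi$ with no constant term. These are polynomials in $w$, because $m>(n-1)N$. The residue at $L=m$ of the $(L-m,L)$ entry of $(D^{-1}Y)^n$ is the constant term of $w\Psi'g_{n-1}$. Integrating by parts $n-1$ times, we find that it equals
$$\frac1{2\pi i}\oint g_{n-1}\,d\Psi=\frac{(-1)^{n-1}}{n!}\,\frac1{2\pi i}\oint w^m\,d(\Psi^n)=\frac{(-1)^n}{n!}\,m\,(\Psi^n)_m.$$
The $(L,L-m)$ entry of $(Z^*)^n$ is $\overline{(\Psi^n)_m}$. By \eqref{eq:En}, $(E_n)_{LL}$ therefore has residue $m|(\Psi^n)_m|^2/n!^2$, and so does $(E_n^*)_{LL}$. Adding the three residues proves (iii), and with it Proposition \ref{p:asym}. \qed

\section{Uniqueness for ellipses and for generic obstacles}\label{s:proofs}

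We now prove the theorems of the introduction. For $a\in\fs$, let $\cI(a)$ be the list consisting of $d_{2,2}$, $d_{2,3}$ and all the coefficients of $\cA_1,\cA_2,\cA_3$. Each entry is continuous on $\fs$. Rotations and reflections of an obstacle induce an action of $O(2)$ on $\fs$, generated by
$$a_k\mapsto e^{i(k+1)\phi}a_k\qquad\text{and}\qquad a_k\mapsto\bar a_k.$$

\vspace{2mm}
\noindent{\em Proof of Theorem \ref{thm:inv}.}
By Lemma \ref{l:connected}, $\tilde\cO$ is connected and $\tilde c=c$. Dilating both obstacles by the same factor, we may assume $c=1$. Proposition \ref{p:data}, Lemma \ref{l:leading} and Proposition \ref{p:asym}(i) then give
\begin{equation}\label{eq:same}
\cI(\tilde a)=\cI(a).
\end{equation}
By Proposition \ref{p:asym}(ii), this contains \eqref{eq:moments}.

Consider the even measure on $\R$ with mass $k|a_k|^2$ at each of $\pm k$. If $\partial\cO$ is analytic, the $a_k$ decay exponentially. The measure then has an exponential moment, so it is determined by its moments. Hence $|\tilde a_k|=|a_k|$ for all $k$. In particular $\tilde\Psi$ extends holomorphically across the unit circle, and $\partial\tilde\cO$ is analytic. \qed

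\vspace{2mm}
The next proposition recovers the phases. It is purely algebraic, and $\tilde a$ need not come from an obstacle.

\begin{prop}\label{p:phases}
Let $N\geq4$, and regard $\C^N$ as the set of $a\in\fs$ with $a_k=0$ for $k>N$. There is a proper real algebraic subset $\mathcal Z_N\subset\C^N$ with the following property. If $a\in\C^N\setminus\mathcal Z_N$, $\tilde a\in\fs$ and $\cI(\tilde a)=\cI(a)$, then $\tilde a\in O(2)a$.
\end{prop}

\begin{proof}
As in the preceding proof, $|\tilde a_k|=|a_k|$ for all $k$, and so $\tilde a\in\C^N$. By Proposition \ref{p:asym}(iii), it follows that $|(\tilde\Psi^n)_m|=|(\Psi^n)_m|$ for $n=2,3$ and $(n-1)N<m\leq nN$.

Assume $a_Na_{N-1}\neq0$. For $1\leq k\leq N-1$ put
$$p_k=\frac{a_{N-k}}{a_N},\qquad u_k=\sum_{i+j=k}p_ip_j,\qquad v_k=\sum_{i+j+h=k}p_ip_jp_h,$$
where the sums run over positive indices. Then
$$(\Psi^2)_{2N-k}=a_N^2(2p_k+u_k),\qquad (\Psi^3)_{3N-k}=a_N^3(3p_k+3u_k+v_k).$$
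Thus the three numbers
\begin{equation}\label{eq:three}
|p_k|,\qquad |p_k+u_k/2|,\qquad |p_k+u_k+v_k/3|
\end{equation}
are the same for $a$ and $\tilde a$. These numbers, and also $d_{2,2}$ and $d_{2,3}$, are invariant under $O(2)$. So we are free to move $\tilde a$ within its orbit.

A rotation multiplies $\tilde p_k$ by $e^{-ik\phi}$, so we may arrange $\tilde p_1=p_1$. Since $u_2=p_1^2\neq0$, \eqref{eq:three} shows that $\tilde p_2$ is either $p_2$ or its mirror image in the line $\R p_1^2$. An element of $O(2)$ acts by $\tilde p_k\mapsto(p_1/\bar p_1)^k\,\overline{\tilde p_k}$. It fixes $\tilde p_1$ and exchanges these two possibilities, so we may also arrange $\tilde p_2=p_2$.

Assume further that
\begin{equation}\label{eq:gen1}
\Im(\bar u_kv_k)\neq0,\qquad 3\leq k\leq N-1.
\end{equation}
Suppose $\tilde p_i=p_i$ for all $i<k$. Then $\tilde u_k=u_k$ and $\tilde v_k=v_k$. By \eqref{eq:three}, $\tilde p_k$ and $p_k$ have the same distances from three points, and by \eqref{eq:gen1} these points are not collinear. So $\tilde p_k=p_k$. By induction, $\tilde a=\eta a$ for some $\eta\in\C$ with $|\eta|=1$.

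To find $\eta$ we use $d_{2,2}$ and $d_{2,3}$. By \eqref{eq:blow}, the two rows of $C_{2,3}(\eta a)$ are $\eta r$ and $\eta(r'+\eta r'')$, where
$$r=(a_1,\sqrt2a_2,\sqrt3a_3),\quad r'=(\sqrt2a_2,2a_3,\sqrt6a_4),\quad r''=(0,a_1^2,\sqrt6a_1a_2).$$
For $C_{2,2}$ we delete the last entries. Hence, for $q=2,3$,
$$d_{2,q}(\eta a)=\alpha_q+2\Re(\eta\gamma_q),$$
where $\alpha_q$ and $\gamma_q$ are polynomials in $a,\bar a$ which do not depend on $\eta$. Moreover
$$\gamma_2=-2a_1^2\bar a_3+O(|a|^5),\qquad \gamma_3=-2a_1^2\bar a_3-6a_1a_2\bar a_4+O(|a|^5).$$
We conclude that $\Re((\eta-1)\gamma_q)=0$ for $q=2,3$. This forces $\eta=1$, provided that
\begin{equation}\label{eq:gen2}
\Im(\bar\gamma_2\gamma_3)\neq0.
\end{equation}

After clearing denominators, each condition we imposed says that a real polynomial on $\C^N$ does not vanish. None of these polynomials is identically zero. For \eqref{eq:gen1}, take $p_1,\dots,p_{k-2}>0$ and $p_{k-1}\notin\R$; then $v_k>0$ and $u_k\notin\R$. For \eqref{eq:gen2}, the term of lowest degree is $12|a_1|^2\Im(\bar a_1a_2a_3\bar a_4)$. We take for $\mathcal Z_N$ the union of their zero sets.
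\end{proof}

\noindent{\em Proof of Theorem \ref{thm:main}.}
Let $\tilde\cO$ have the same small resonances as the connected obstacle $\cO$. As above, $\tilde\cO$ is connected, $\tilde c=c$, and \eqref{eq:same} holds. It is enough to show that $\tilde a\in O(2)a$.

In case (c), Theorem \ref{thm:inv} gives $|\tilde a_k|=|a_k|$ for all $k$, and a rotation adjusts the one remaining phase. The ellipses are the obstacles with $\Psi=w+a_1w^{-1}$. Case (b) is Proposition \ref{p:phases}.

For (a), let $\mathcal F_p$ be the set of $a\in\fs$ for which there is an $\tilde a\in\fs$ with
$$\cI(\tilde a)=\cI(a),\qquad \operatorname{dist}_{\ell^2}(\tilde a,O(2)a)\geq1/p.$$
We claim that $\mathcal F_p$ is closed. Suppose $a^{(i)}\in\mathcal F_p$ and $a^{(i)}\to a$, and choose corresponding sequences $\tilde a^{(i)}$. By Proposition \ref{p:asym}(ii), the sums $\sum_kk^{2j+1}|\tilde a^{(i)}_k|^2$ are bounded in $i$ for every $j$. So a subsequence of the $\tilde a^{(i)}$ converges in $\fs$. Since $\cI$ is continuous, its limit shows that $a\in\mathcal F_p$.

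Thus $\mathcal G=\cX\setminus\bigcup_{p\geq1}\mathcal F_p$ is a $G_\delta$ set. For $a\in\mathcal G$, equation \eqref{eq:same} implies $\tilde a\in O(2)a$. By Proposition \ref{p:phases}, $\mathcal G$ contains $\cX\cap(\C^N\setminus\mathcal Z_N)$ for every $N\geq4$. The union of these sets is dense in $\cX$, because $\cX$ is open and the truncations of any $a\in\fs$ converge to $a$. \qed

\end{document}
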